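# Gumbel fluctuations for branching random walks among random catalysts in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study continuous-time branching random walks whose branching rate depends on the position. In every dimension and every bounded recurrent medium, we prove that the maximal displacement is tight around its median. In stationary ergodic media, we prove that first passage times have quenched, randomly shifted Gumbel fluctuations, and we identify the Gumbel exponent. This holds almost surely and for all distant targets in isotropic media on $\mathbb R^d$, in all ergodic media on $\mathbb Z$, and for sparse i.i.d. catalysts on $\mathbb Z^d$, $d\ge3$. For general ergodic media on $\mathbb Z^d$ it holds in every direction along a set of distances of density one. The proof needs only first-order information about the medium.

## 1. Introduction

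### 1.1 Previous results

Carmona and Hu [CH] showed that the front of a branching random walk with one catalyst has fluctuations of order one, governed by a randomly shifted Gumbel law. Laws of this type are also known for other localized branching rates [LS88, BH, Bu, NS], for homogeneous media [LS87, A, KLZ], and for one-dimensional periodic media [LTZ]. These results rest on sharp asymptotics from renewal theory, spectral theory or ballot estimates.

For disordered media, the results on order-one fluctuations are one-dimensional.

- Lalley and Sellke [LS92] proved that the maximum of a recurrent branching diffusion on the line converges after a rescaling of space.
- For i.i.d. branching rates on $\mathbb Z$, bounded away from $0$ and $\infty$, Černý and Drewitz [CD] proved an invariance principle. Kriechbaum [K] proved annealed tightness of the maximum and of the hitting times.
- Quenched tightness of the maximum is due to Černý, Drewitz and Oswald [CDO] for branching Brownian motion, and to Černý and Dalessi [CDa] on $\mathbb Z$.

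For random media in dimension $d\ge2$, the best results I know are shape theorems [CP]. Kriechbaum [K, §1.1] asks whether the centred quantities converge in law, and whether tightness holds in higher dimension. We address both questions, with centring at quenched medians.

### 1.2 The models

We treat two models together. In both, $d\ge1$ is arbitrary and the medium $\xi$ may vanish on large sets.

- **(L)** The space is $\mathbb X=\mathbb Z^d$ and $\xi:\mathbb X\to[0,b]$. Particles perform rate-one simple random walks and split in two at rate $\xi(x)$. This is the model of [CD, K, CDa].
- **(C)** The space is $\mathbb X=\mathbb R^d$ and $\xi:\mathbb X\to[0,1]$ is measurable. At rate one a particle jumps to a uniform point $y$ of the unit ball around it. On landing it splits in two with probability $\xi(y)$.

For fixed $\xi$, $P_x$ denotes the law of the process started from one particle at $x$. Let $\mathcal N_t(B)$ be the number of particles in $B$ at time $t$, and let $B_x=\{y\in\mathbb X:|y-x|\le1\}$.

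Put $\rho=1+b$ in (L) and $\rho=1$ in (C). In (L), add idle events at rate $b-\xi(x)$, so that in both models events occur at rate $\rho$. Regard each event as replacing the particle by one or two children at a common position. This defines a tree in which a vertex $v$ has a generation $|v|$, a position $X_v$ and a birth time $S_v$. *The lifetimes are i.i.d. exponential of rate $\rho$, independent of the tree and the positions.* Let $\mathcal F_k$ be generated by the vertices of generation at most $k$, with their positions and birth times.

A *target* is a nonempty subset of $\mathbb Z^d$ in (L). In (C) it is a nonempty closed set that is a union of closed unit balls. Let $H_A$ be the first time a particle is in the target $A$, and put
$$u_A(x,t)=P_x(H_A\le t),\qquad m_A(x)=\inf\{t:u_A(x,t)\ge\tfrac12\},\qquad m_A=m_A(0).$$

### 1.3 New results

Call $\xi$ *recurrent* if it is not almost everywhere zero and $B_0$ is $P_0$-a.s. occupied at arbitrarily large times. Every nonzero medium is recurrent if $d\le2$. In any dimension, so is every medium with $\inf\xi>0$, and almost every ergodic medium considered below.

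**Theorem 1 (tightness).** *Let $\xi$ be recurrent. The family $(H_A-m_A)$, indexed by all targets, is tight under $P_0$. Let $\varphi(x)=|x|$, or $\varphi(x)=x\cdot e$ for a unit vector $e$, and let $M_t$ be the maximum of $\varphi$ over the particles at time $t$. Then $(M_t-\operatorname{med}M_t)_{t\ge0}$ is tight.*

From now on, an *ergodic medium* is a random field $\xi$ with law $\mathbb P$ that is jointly measurable, stationary and ergodic under the translations of $\mathbb X$, and satisfies $\mathbb E\xi(0)>0$. Write $[x]$ for the coordinatewise integer part. By Lemma 3.1, the Lyapunov exponent
$$\Lambda(x,t)=\lim_{n\to\infty}\tfrac1n\log E_0\,\mathcal N_{nt}(B_{[nx]})$$
exists and is deterministic. For $x\ne0$ it has a unique zero $t=\mu(x)$, and
$$\lambda(x):=\partial_t\Lambda(x,\mu(x))$$
exists, is positive, and depends only on the direction of $x$. It plays the role of the Malthusian parameter of [CH].

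For a target $A$, an integer $k$ and $\lambda>0$, define
$$Z_{A,k}=\sum_{|v|=k}u_A(X_v,m_A-S_v),$$
$$\mathcal E(A,k,\lambda)=E_0\sup_{t\in\mathbb R}\Big|P_0(H_A>m_A+t\mid\mathcal F_k)-\exp\big(-Z_{A,k}\,e^{\lambda t}\big)\Big|.$$
If $\mathcal E$ is small, then given $\mathcal F_k$ the variable $\lambda(m_A-H_A)-\log Z_{A,k}$ is close to standard Gumbel.

**Theorem 2 (Gumbel law for all targets).** *Consider an ergodic medium for which $\lambda(\cdot)$ is a constant $\lambda$. For $\mathbb P$-a.e. $\xi$ the following holds. For all targets $A_n$ and integers $k_n\to\infty$ with $k_n=o(\operatorname{dist}(0,A_n))$, the sequence $\log Z_{A_n,k_n}$ is tight and*
$$\mathcal E(A_n,k_n,\lambda)\to0. \tag{1.1}$$
*Moreover, there are $\mathcal F_{k_n}$-measurable $Z_n'$, with $\log Z'_n$ tight, such that locally uniformly in $t$*
$$E_0\Big|P_0\big(\mathcal N_{m_{A_n}+t}(A_n)=0\mid\mathcal F_{k_n}\big)-\exp(-Z_n'e^{\lambda t})\Big|\to0. \tag{1.2}$$

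*The function $\lambda(\cdot)$ is constant in each of these cases:*

1. *model (C), in any dimension, when the law of $\xi$ is invariant under $O(d)$;*
2. *model (L) with $d=1$;*
3. *model (L) with $d\ge3$ and $\xi$ i.i.d., equal to $b$ with probability $p$ and to $0$ otherwise, when $0<p<p_0(b,d)$. Here $\lambda=b$.*

Case 1 includes catalytic balls centred at the points of a Poisson process. For $A=\{\varphi\ge r\}$, the event in (1.2) is $\{M_{m_A+t}<r\}$.

**Theorem 3 (general media on $\mathbb Z^d$).** *Consider any ergodic medium in model (L). Either let $A=\{0\}$ and $x\neq0$, or let $A=\{y:y\cdot e\ge0\}$ and let $x$ minimize $\mu$ on $\{y\cdot e=1\}$. Put $A_n=A+[nx]$, and let $k_n\to\infty$ with $k_n=o(n)$. Then $\log Z_{A_n,k_n}$ is tight for a.e. $\xi$, and*
$$\mathbb E\,\mathcal E(A_n,k_n,\lambda(x))\to0$$
*along a deterministic set of integers $n$ of density one.*

For $e=e_1$ the half-spaces are $A_n=\{y_1\ge n\}$.

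**Theorem 4 (convergence in law on $\mathbb Z$).** *Consider any ergodic medium in model (L) with $d=1$. Let $H_n$ be the hitting time of $n\geq1$ and $m_n$ its median. Let $M_t$ be the rightmost position, and $\tilde m_n=\inf\{t:P_0(M_t\ge n)\ge\frac12\}$. For a.e. $\xi$ there is a random variable $Z\in(0,\infty)$ such that*
$$\lim_{n\to\infty}P_0(H_n-m_n>t)=E_0\exp(-Ze^{\lambda t})\qquad(t\in\mathbb R),$$
$$\lim_{t\to\infty}\ \sup_{n\ge1}\Big|P_0(M_t<n)-E_0\exp\big(-Ze^{\lambda(t-\tilde m_n)}\big)\Big|=0 .$$

Three things are not proved here. We do not compute the medians beyond first order. For $d\ge2$ we do not show that the random shifts converge. We do not remove the exceptional set of $n$ in Theorem 3.

### 1.4 Method

We study the ancestral line of the first particle to reach $A$. Given everything else, its birth times are uniform order statistics conditioned to stay above a wall created by its competitors. Where the line comes close to the wall, it is almost first at its current position, and a first-moment bound then fixes its average lifetime. A monotonicity argument carries this information down to all large generations: the average lifetime is $1/(\rho+\lambda)$ on every scale (Section 4).

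It follows that shortening a long stretch of the line by a total time $h$ multiplies probabilities by $e^{-\lambda h}+o(1)$. This forces the Gumbel law (Section 5).

## 2. Tightness

### 2.1 Elementary estimates

Put $\beta=16\rho$. Let $\Gamma_k(t)$ be the probability that a sum of $k$ lifetimes is at most $t$. The Poisson and gamma formulas give, for $\theta\ge1$,
$$\Gamma_{k+1}(t)\le\frac{\rho t}{k+1}\Gamma_k(t),\qquad \theta^ke^{-\rho(\theta-1)t}\,\Gamma_k(t)\le\Gamma_k(\theta t)\le\theta^k\Gamma_k(t). \tag{2.1}$$
There are at most $2^k$ vertices in generation $k$, and
$$2^k\Gamma_k(t)\le(2e\rho t/k)^k\le e^{-k}\qquad(k\ge\beta t). \tag{2.2}$$
Since jumps have length at most one, $m_A>\operatorname{dist}(0,A)/\beta$ whenever $\operatorname{dist}(0,A)\ge1$.

The line that always follows the first child is a random walk $\zeta$ whose law does not depend on $\xi$. We use the following standard bound.

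**(RW)** If $t\ge1$ and $|x-y|\le Rt$, then with $P_x$-probability at least $e^{-C_Rt}$ we have $\zeta_t=y$ in (L), and $\zeta_t\in B_y$ in (C).

There is also $c>0$ such that, for $|x-y|\le1$ and $t\ge0$,
$$u_A(y,t+1)\ge c\,u_A(x,t),\qquad E_y\mathcal N_{t+1}(B_z)\ge c\,E_x\mathcal N_t(B_z). \tag{2.3}$$
In (L), require $\zeta_1=x$. In (C), require $\zeta$ to make exactly two jumps in $[0,1]$. Its third jump then occurs an exponential time later, with a landing density bounded below on $B_x$, so it can imitate the first jump from $x$. The contributions that need no jump from $x$ arise only if $x\in A$ or $x\in B_z$. They are matched by moving into that set by time $1$ and waiting.

Suppose the starting point is outside $A$. An *entry* is a first child that lies in $A$ and has no strict ancestor in $A$. Then $H_A$ is the smallest birth time of an entry. Distinct entries have distinct parents, so their birth times are a.s. distinct.

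### 2.2 Proof of Theorem 1

The first lemma is an argument of Dekking–Host type [DH].

**Lemma 2.1.** *Let $\xi$ be recurrent. For every $\varepsilon>0$ there is $T$ such that, for all targets $A$ and all $t$, $u_A(0,t)\ge\varepsilon$ implies $u_A(0,t+T)\ge1-\varepsilon$.*

*Proof.* A particle in $B_0$ has probability at least $c_K>0$ of having $K$ descendants in $B_0$ one time unit later. By recurrence, the first time $\sigma_K$ at which $B_0$ contains at least $K$ particles is a.s. finite. By (2.3),
$$P_0(H_A>s+t+1)\le P_0(\sigma_K>s)+(1-c\varepsilon)^K .$$
Choose $K$ and then $s$. ∎

Thus $H_A<\infty$ a.s., and $(H_A-m_A)$ is tight. For the maximum we must show that the front cannot jump. As in [CDO], we first compare two solutions far ahead of the front. We then use a comparison on a cone in place of their one-dimensional Sturmian principle.

**Lemma 2.2.** *For every $T$ there is $L$ with the following property. If $A'\subset A$ are targets with $\operatorname{dist}(A',\mathbb X\setminus A)\ge L$, then*
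$$u_{A'}(x,t+T)\le u_A(x,t)\qquad\text{whenever }t\ge1\text{ and }\operatorname{dist}(x,A)\le\beta t. \tag{2.4}$$

*Proof.* Let $\nu$ be the number of entries of $A$ born by time $t$. Write $U(x,t)=E_x\nu=\sum_ka_k\Gamma_k(t)$, where $a_k\le2^k$ is the expected number of entries in generation $k$.

First suppose that $t\ge1$ and $\beta t\le\operatorname{dist}(x,A)\le\beta t+1$. Only $k\ge\beta t$ contribute to $U$. We claim
$$U(x,t-1)\le e^{-15}U(x,t),\qquad U(x,t+T)\le C_TU(x,t),\qquad U(x,t)\le6u_A(x,t). \tag{2.5}$$

The first bound follows from $\Gamma_k(t-1)\le e^{\rho-k/t}\Gamma_k(t)$.

For the second, (2.1) bounds the terms with $k\le\kappa(t+T)$ by $e^{\kappa T(1+T)}U(x,t)$. The other terms sum to at most $\sum_{k>\kappa t}(2e\rho/\kappa)^k$. For a large constant $\kappa$ this is less than $U(x,t)$, because $U(x,t)\ge e^{-Ct}$ by (RW).

For the third, condition on the tree and the positions. Let $v\ne w$ be entries with $k=|v|\le|w|$. Besides their common lifetimes, $S_v$ and $S_w$ contain $i$ and $l$ further ones, where $1\le i\le l$. Given $v,i,l$, there are at most $2^l$ choices of $w$. Since $\Gamma_i(r)\Gamma_l(r)\le\Gamma_{i+l}(2r)\le4^l\Gamma_{i+l}(r)$,
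$$P(S_v\le t,\ S_w\le t)\le4^l\Gamma_{k+l}(t)\le4^{-l}\Gamma_k(t).$$
Hence $E_x\nu^2\le2U(x,t)(1+\sum_ll2^{-l})=6U(x,t)$, and Cauchy–Schwarz completes (2.5).

If $A'$ is reached by time $t+T$ through an entry born after time $t-1$, then a distance $L-1$ is covered within time $T+1$ of that birth. Therefore
$$u_{A'}(x,t+T)\le U(x,t-1)+\varepsilon_LU(x,t+T),$$
where $\varepsilon_L\to0$ by (2.2). For large $L$, (2.5) now gives $u_{A'}(x,t+T)\le u_A(x,t)$ at these points $(x,t)$.

The same inequality is trivial for $x\in A$. It also holds for large $L$ if $t=1$, $x\notin A$ and $\operatorname{dist}(x,A)\le\beta$, since then the right side is bounded below and the left side tends to $0$.

Now start from any $(x,t)$ as in (2.4). Freeze each line of descent as soon as its position and the time remaining until $t$ are of one of these three kinds. If $(x_i,t_i)$ are the frozen pairs, the branching property gives
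$$1-u_A(x,t)=E_x\prod_i(1-u_A(x_i,t_i))\le E_x\prod_i(1-u_{A'}(x_i,t_i+T))=1-u_{A'}(x,t+T).\qquad∎$$

Write $H_r,m_r$ for the target $\{\varphi\ge r\}$. Then $m_r$ increases to infinity. Since $P_0(H_{r+1}\le m_r+1)\ge c$, Lemma 2.1 gives $m_{r+1}\le m_r+C$. Lemma 2.2, with $T=1$ and $t\uparrow m_r$, gives $m_{r+L}\ge m_r+1$ for large $r$ and some integer $L$.

Let $r(t)=\max\{r\in\mathbb N:m_r\le t\}$. For fixed $j$ and large $t$,
$$m_{r(t)+jL}\ge t-C+j,\qquad t-C(jL+1)\le m_{r(t)-jL}\le t-j .$$
Choose $j$ large. By the first bound and Lemma 2.1, $M_t<r(t)+jL$ with probability close to one. By the second, $H_{r(t)-jL}\in[t-C_j,t]$ with probability close to one. Following first children from that moment to time $t$ produces a tight displacement. So $M_t-r(t)$ is tight as $t\to\infty$, and bounded times are covered by (2.2). This proves Theorem 1. ∎

Since $r(t)-r\ge(t-m_r)/C-1$ for integers $r\geq 1$ with $m_r\le t$, we also obtain
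$$P_0(M_t<r)\to0\quad\text{as }t-m_r\to\infty,\text{ uniformly in }r\ge1. \tag{2.6}$$

## 3. First-order facts

In this section and the next, the medium is ergodic.

**Lemma 3.1.** *There is a deterministic, concave, positively homogeneous function $\Lambda$ on $\mathbb R^d\times(0,\infty)$ such that a.s., for every $R$,*
$$\log E_0\mathcal N_t(B_x)=\Lambda(x,t)+o(t)\quad\text{uniformly in }x\in\mathbb X,\ |x|\le Rt. \tag{3.1}$$
*It has the following properties.*

(a) *$\lambda_0:=\Lambda(0,1)>0$. For $x\ne0$, $\Lambda(x,\cdot)$ is strictly increasing and has a unique zero $\mu(x)$. With $\mu(0)=0$, the function $\mu$ is convex and positively homogeneous.*

(b) *$\partial_t\Lambda$ exists and is continuous. Hence $\lambda(\cdot)\ge\lambda_0$ is continuous on $\mathbb R^d\setminus\{0\}$.*

(c) *If $x,y\ne0$ and $\mu(x+y)=\mu(x)+\mu(y)$, then $\lambda(x)=\lambda(y)$.*

*Proof.* Let $G(x,y;t)=\inf_{z\in B_x}E_z\mathcal N_t(B_y)$. Then
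$$G(x,z;s+t)\ge G(x,y;s)G(y,z;t),$$
and $e^{-C_Rt}\le G(x,y;t)\le e^{\rho t}$ for $t\ge1$, $|x-y|\le Rt$.

For integer $(x,t)$, Kingman's theorem shows that $n^{-1}\log G(0,nx;nt)$ converges a.s. and in $L^1$. For each $z\in\mathbb X$ we have $G(z,z+(n+2)x;(n+2)t)\ge c\,G(0,nx;nt)$, with $c$ independent of $n$. So the limit is translation invariant, and equals a constant $\Lambda(x,t)$. This constant extends by homogeneity to rational points, where it is superadditive and locally bounded. It therefore extends to a continuous concave function.

For uniformity, approximate $x/t$ by a point $v$ of a finite rational $\varepsilon$-net. Choose integers $n_\pm=(1\pm\varepsilon)t+O(1)$ with $n_\pm v\in\mathbb Z^d$. For large $t$,
$$e^{-C\varepsilon t}G(0,n_-v;n_-)\le G(0,x;t)\le e^{C\varepsilon t}G(0,n_+v;n_+).$$
Also $G(0,x;t)\le E_0\mathcal N_t(B_x)\le CG(0,x;t+1)$ by (2.3). This proves (3.1).

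(a) Let $\kappa_t$ count the splits on the first-child line up to time $t$. Then $E_0\mathcal N_t(B_0)=E_0[2^{\kappa_t};\zeta_t\in B_0]$. The probability $P_0(\zeta_t\in B_0)$ decays polynomially, so conditionally on this event $\zeta$ makes at least $t/2$ jumps with probability tending to one. By Jensen's inequality and stationarity,
$$\mathbb E\log E_0\mathcal N_t(B_0)\ge(\log2)\,\mathbb EE_0[\kappa_t\mid\zeta_t\in B_0]-o(t)\ge ct .$$
Thus $\lambda_0>0$. Superadditivity gives $\Lambda(x,t+s)\ge\Lambda(x,t)+\lambda_0s$, and (2.2) gives $\Lambda(x,t)<0$ for $t<|x|/\beta$. So $\mu$ is well defined. It is subadditive because $\Lambda$ is superadditive.

(b) The expected number of generation-$k$ particles alive in $B_x$ at time $t$ has the form
$$e^{-\rho t}c_k(x)t^k,\qquad c_k(x)\ge0. \tag{3.2}$$
Hence $\Lambda(x,t)+\rho t$ is convex in $\log t$. It is also concave in $t$. These facts give opposite inequalities between its left and right derivatives, so it is differentiable in $t$. Continuity follows because pointwise convergence of differentiable concave functions to a differentiable limit implies locally uniform convergence of the derivatives.

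(c) For small $|s|$, superadditivity gives $\Lambda(x+y,\mu(x+y)+s)\ge\Lambda(x,\mu(x)+s)$, with equality at $s=0$. So $\lambda(x+y)=\lambda(x)$, and likewise $\lambda(x+y)=\lambda(y)$. ∎

The next lemma uses the classical device of an embedded branching process; compare [CP].

**Lemma 3.2.** *Almost every $\xi$ is recurrent. Moreover, for every $\delta>0$ there is $Q=Q(\xi,\delta)<\infty$ such that, with $z=0$,*
$$m_A(z)\le t+(1+\delta)\mu(y-z)+Q+Q\log\frac1{u_A(y,t)} \tag{3.3}$$
*for all targets $A$, all $y\in\mathbb X$ and all $t\ge0$.*

*Proof.* We first show that a.s. there are $c,s_0>0$ with
$$P_0\big(\mathcal N_s(B_y)\ge e^{cs}\big)\ge c\qquad\text{whenever }s\ge s_0\vee(1+\delta)\mu(y). \tag{3.4}$$
On the compact convex set $V=\{v:(1+\delta)\mu(v)\le1\}$ we have $\Lambda(v,1)\ge\gamma:=\lambda_0\delta/(1+\delta)$. Fix a rational $v\in V$. For an integer $L$ with $Lv\in\mathbb Z^d$, put $G_i=G(iLv,(i+1)Lv;L)$ and $\Pi_n=G_0\cdots G_{n-1}$. The Birkhoff limit of $(nL)^{-1}\log\Pi_n$ is a conditional expectation of $L^{-1}\log G_0$, so it tends to $\Lambda(v,1)$ in $L^1$ as $L\to\infty$. Almost surely, we can therefore choose $L$ for which it exceeds $\gamma/2$.

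Keep only particles that lie in $B_{iLv}$ at time $iL$ for each successive $i$. Thin them independently so that each particle kept at stage $i$ has mean offspring exactly $G_i$. The number kept at stage $n$, divided by $\Pi_n$, is a mean-one martingale. Its $n$th increment has variance at most $C_L/\Pi_n$, so it is bounded in $L^2$. By Paley–Zygmund, $P_0(\mathcal N_{nL}(B_{nLv})\ge e^{\gamma nL/2})$ is bounded below for large $n$.

Apply this to a finite rational $\varepsilon$-net of $V$. Given $(y,s)$, choose $v$ in the net within $\varepsilon$ of $y/s$, and let $n=\lfloor(1-\varepsilon)s/L\rfloor$. By (RW), each particle in $B_{nLv}$ at time $nL$ independently has a descendant in $B_y$ at time $s$ with probability at least $e^{-C\varepsilon s}$. Taking $\varepsilon$ small proves (3.4).

Let $\mathcal R$ be the event that $B_0$ is occupied at arbitrarily large times, and let $q(x)=P_x(\mathcal R)$. By (3.4), $q(0)>0$ a.s. Replacing $B_0$ by another unit ball changes $\mathcal R$ only by a null set, so $q$ is a stationary field. Let $X^{(k)}$ be the position of the first-child line in generation $k$. Since $P_0(\mathcal R\mid\mathcal F_k)\ge q(X^{(k)})$, Lévy's zero–one law gives $q(X^{(k)})\to0$ on $\mathcal R^c$. But under the joint law of medium and process, each $q(X^{(k)})$ is distributed as $q(0)>0$. By Fatou's lemma, $\mathcal R^c$ is null.

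Finally, let $u=u_A(y,t)>0$ and $s=s_0+(1+\delta)\mu(y)+c^{-1}\log(1/u)$. With probability at least $c$, there are at least $1/u$ particles in $B_y$ at time $s$. By (2.3), $u_A(0,s+t+1)$ is then bounded below by a positive constant. Lemma 2.1 gives (3.3). ∎

Put
$$a(x)=\frac1{\rho+\lambda(x)}.$$
We now show that a particle which is almost first at its position has ancestors of average lifetime close to $a$.

**Lemma 3.3.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for a.e. $\xi$ and $P_0$-a.s., all but finitely many vertices $v$ satisfy $S_v\ge|v|/\beta$, $S_v\ge\mu(X_v)-\varepsilon|v|$, and*
$$S_v\le\mu(X_v)+3\delta|v|\quad\Longrightarrow\quad X_v\ne0\ \text{ and }\ \big|S_v/|v|-a(X_v)\big|\le\varepsilon .$$

*Proof.* The first claim follows from (2.2) and Borel–Cantelli. Define
$$I(x,t)=\inf_{t'>0}\big[\Lambda(x,t')+\rho(t'-t)-\log(t'/t)\big].$$
Suppose $I(x,t)<0$, and choose $t'$ making the bracket negative. By (3.2), the expected number of generation-$k$ particles alive in $B_y$ at time $s$ is at most
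$$e^{\rho(kt'-s)}\Big(\frac s{kt'}\Big)^kE_0\mathcal N_{kt'}(B_y).$$
By (3.1), this is at most $e^{-ck}$ when $k$ is large and $(y/k,s/k)$ is near $(x,t)$. A particle born in $[s-1,s]$ is alive at time $s$ with probability at least $e^{-\rho}$. Summing over polynomially many $(y,s)$ and using Borel–Cantelli, we see that only finitely many of the points $(X_v,S_v)/|v|$ lie in some neighbourhood of $(x,t)$.

By a countable covering, a.s. all finite limit points of $(X_v,S_v)/|v|$ lie in the closed set $\mathcal K=\{|x|\le1,\ t\ge1/\beta,\ I(x,t)\ge0\}$. On $\mathcal K$ we have $\Lambda\ge I\ge0$, so $t\ge\mu(x)$. This gives the second claim.

If $(x,t)\in\mathcal K$ and $t=\mu(x)$, then $x\ne0$ and the infimum is attained at $t'=t$. Differentiating gives $\lambda(x)+\rho-1/t=0$, that is, $t=a(x)$. The third claim follows by compactness and the continuity of $a$. ∎

## 4. The winning line

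Fix a target $A\not\ni0$ and write $H=H_A$. The *winner* is the entry born at time $H$. Let $v_0,\dots,v_N$ be its ancestral line, and abbreviate $X_j=X_{v_j}$ and $S_j=S_{v_j}$. Note that $N\ge\operatorname{dist}(0,A)$ and $|X_j|\le j$.

For $1\le j<N$, let $D_j$ be the time, measured from $S_j$, that the family of the sibling of $v_j$ needs to reach $A$. Put $D_j=\infty$ if there is no sibling or its family never reaches $A$. Put $D_N=0$ and $u_A(x,\infty)=1$. The *wall* is
$$W_j=H-D_j\qquad(1\le j\le N).$$
The line wins exactly when $S_j>W_j$ for all $j<N$. We use two conditional laws.

**(i)** Condition on the tree, the positions, the identity of the winner, the value of $H$, and all lifetimes except those of $v_0,\dots,v_{N-1}$. This fixes the wall. The unconditioned density of the birth times along a line is $\rho^Ne^{-\rho S_N}$. Hence $(S_1,\dots,S_{N-1})$ is uniform on
$$\{0<s_1<\dots<s_{N-1}<H:\ s_j>W_j\text{ for all }j<N\}. \tag{4.1}$$

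**(ii)** Condition instead on the winning line, with its positions, its birth times and the indices at which it has siblings. The families of the siblings are then independent, and the $j$th has law $P_{X_j}$ conditioned on $D_j>H-S_j$. This conditioning makes $D_j$ stochastically larger. So $u_A(X_j,D_j)<p$ has conditional probability at most $p$, and
$$P_0\big(u_A(X_j,D_j)\ge\eta j^{-2}\text{ for all }1\le j\le N\big)\ge1-2\eta\qquad(0<\eta<1). \tag{4.2}$$

**Lemma 4.1.** *For all $\delta,\eta,\bar a>0$ there is $C_0$ with the following property. Let $(S_j)_{j<N}$ be uniform on a nonempty set (4.1), and let $S_N=W_N=H\le\bar aN$. Suppose that $W_j\le w_0+\alpha j$ for $1\le j\le N$, where $w_0\ge0$ and $0<\alpha\le\bar a$. Then with probability at least $1-\eta$,*
$$(H/N-\delta)k-C_0\le S_k\le w_0+(\alpha+\delta)k+C_0\qquad(1\le k\le N).$$

It is essential below that $C_0$ does not depend on $w_0$.

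*Proof.* We use the Holley–Preston inequality [P, KR]: if probability densities on $\mathbb R^{N-1}$ satisfy $f(s\wedge s')g(s\vee s')\ge f(s)g(s')$, then $g$ stochastically dominates $f$. Applied to uniform densities, it shows that the law on (4.1) increases when we raise the wall, the starting value $0$, or the final value $H$.

Let $U_1<\dots<U_{N-1}$ be uniform order statistics on $[0,1]$, and let $U_N=1$. Binomial Chernoff bounds give $P(|NU_k-k|>\delta'k)\le Ce^{-ck}$, uniformly in $N$. So for every $\delta'>0$ there is $C'$ such that, with probability at least $1-\eta/2$,
$$|NU_k-k|\le\delta'k+C'\qquad\text{for all }k\le N. \tag{4.3}$$
Removing the wall shows that $(S_k)$ dominates $(HU_k)$. This gives the lower bound.

For the upper bound, let $\tilde S_k=w_0+C''+(\alpha+\delta/2)NU_k$. Choose $\delta'<\delta/(2\bar a+\delta)$ and $C''>(\bar a+\delta)C'$. On the event (4.3),
$$w_0+\alpha k<\tilde S_k<w_0+(\alpha+\delta)k+2C''.$$
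In particular $\tilde S$ is above the wall on this event, so conditioning $\tilde S$ to be above the wall only increases its probability. The conditioned $\tilde S$ dominates $S$. ∎

**Proposition 4.2.** *For a.e. $\xi$, every small $\varepsilon>0$ and every $K_0$, there is $K$ such that the following has $P_0$-probability at least $1-\varepsilon$ for all sufficiently distant targets $A$. There is $\hat\jmath\in[K_0,N]$ such that*
$$a(X_N)-2\varepsilon\le S_k/k\le a(X_{\hat\jmath})+2\varepsilon\qquad(K\le k\le N), \tag{4.4}$$
*and both $j=\hat\jmath$ and $j=N$ satisfy*
$$u_A(X_j,D_j)\ge j^{-3},\qquad W_j\ge\mu(X_j)-2\varepsilon j,\qquad\mu(X_j)\ge j/(2\beta). \tag{4.5}$$

*Proof.* Let $\eta=\varepsilon/10$. Take $\delta$ from Lemma 3.3, with $3\delta<\varepsilon<1/(2\beta)$. Put $\bar a=1+\max_{|y|\le1}\mu(y)$.

By Lemma 2.1, $H\le m_A+T$ with probability at least $1-\eta$. Suppose this and the event in (4.2) hold. Apply (3.3) with $y=X_j$, $t=D_j$ and a sufficiently small value of its parameter $\delta$. This gives a constant $C_1$, independent of $A$, with
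$$W_j\le\mu(X_j)+\delta j+C_1\le\bar aj+C_1\qquad(1\le j\le N). \tag{4.6}$$
For distant $A$, the first inequality also gives $H=W_N\le\bar aN$.

Let $C_0$ come from Lemma 4.1. Choose $K_1\ge\max(K_0,1/\eta,(C_0+C_1)/\delta)$ so that, with probability at least $1-\eta$, the conclusions of Lemma 3.3 hold for all $|v|\ge K_1$. Put
$$w_0=C_1+\bar aK_1,\qquad\alpha=\max_{1\le j\le N}\frac{W_j-w_0}j,$$
and let $\hat\jmath$ attain the maximum. For distant $A$, we have $H>w_0$ with probability at least $1-\eta$. Then $0<\alpha\le\bar a$. Also $w_0<W_{\hat\jmath}\le C_1+\bar a\hat\jmath$, which forces $\hat\jmath>K_1$.

The number $\alpha$ and the events (4.6) and $\{H>w_0\}$ are determined by the conditioning in (i). So Lemma 4.1 applies, and we assume its conclusion. Since $W_{\hat\jmath}=w_0+\alpha\hat\jmath$ and $W_N=S_N$, for $j\in\{\hat\jmath,N\}$ we get
$$W_j\le S_j\le W_j+\delta j+C_0\le\mu(X_j)+3\delta j .$$
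Lemma 3.3 and (4.2) now give (4.5), together with $|S_j/j-a(X_j)|\le\varepsilon$. In particular
$$H/N\ge a(X_N)-\varepsilon,\qquad\alpha\le S_{\hat\jmath}/\hat\jmath\le a(X_{\hat\jmath})+\varepsilon .$$
Inserting these in Lemma 4.1 gives (4.4) with $K=(w_0+C_0)/\delta$. The discarded events have total probability at most $6\eta$. ∎

## 5. From the winning line to the Gumbel law

The next proposition does not use ergodicity.

**Proposition 5.1.** *Let $\xi$ be recurrent, let $A_n$ be targets, and let $k_n\to\infty$ with $k_n=o(\operatorname{dist}(0,A_n))$. Then $\log Z_{A_n,k_n}$ is tight. Suppose in addition that, for some $\lambda>0$, the winning lines satisfy*
$$\frac{S_{ik_n}}{ik_n}\to\frac1{\rho+\lambda}\quad\text{in probability, for }i=1,2,4. \tag{5.1}$$
*Then (1.1) and (1.2) hold, with $\log Z'_n$ tight.*

*Proof.* We drop the index $n$ and write $u=u_A$, $m=m_A$, $Z=Z_{A,k}$. For $|v|=k$ put $p_v(s)=u(X_v,s-S_v)$, and let
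$$\Phi(s)=P_0(H>s\mid\mathcal F_k)=\prod_{|v|=k}(1-p_v(s)),\qquad Y(s)=-\log\Phi(s).$$

**Step 1: shortening the winning line.** Fix $h>0$ and a window $[i,j)$ with $j\le N$; we allow $j=N$. Let $\Sigma=S_j-S_i$. On $\{\Sigma>h\}$, let $\Psi_{i,j}$ multiply the lifetimes of $v_i,\dots,v_{j-1}$ by $1-h/\Sigma$, and change nothing else.

The winner is advanced by exactly $h$, and every other entry by at most $h$. So the winner does not change, and $\Psi_{i,j}$ is injective. For a fixed line, the sum of these lifetimes is gamma distributed and independent of their proportions, and the map translates the sum by $-h$. Summing over possible winners, we get for every event $F$
$$P\big(\Psi_{i,j}(F\cap\{\Sigma>h\})\big)=E[J_{i,j};F],\qquad J_{i,j}=e^{\rho h}\Big(1-\frac h\Sigma\Big)^{j-i-1}\mathbf 1_{\{\Sigma>h\}} . \tag{5.2}$$

**Step 2: $\log Y(m+t)$ is tight for each $t$.** Let $x\notin A$ and $t\ge2h$. Apply (5.2) under $P_x$ with the window $[0,N)$ and $F=\{t<H\le t+h,\ N\le\beta(t+h)\}$. On $F$ we have $J_{0,N}\ge e^{-3\beta h}$, and the image of $F$ lies in $\{H\le t\}$. With (2.2) this gives
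$$u(x,t+h)\le C_hu(x,t)+e^{-t}.$$
Let $y=-\log(1-u)$. Requiring the root to live longer than $h$ gives $y(x,t+h)\le y(x,t)+\rho h$. Use the first inequality when $u(x,t)\le1/(4C_h)$, and the second otherwise. For large $t$ this yields
$$y(x,t+h)\le C_h'y(x,t)+2e^{-t}.$$

With probability tending to one, $\max_{|v|=k}S_v\le Ck$. Also $k=o(m)$. Summing over generation $k$ therefore gives, for fixed $t$ and $h$,
$$Y(m+t)\le Y(m+t+h)\le C_h'Y(m+t)+o(1)\quad\text{in probability}.$$
By Lemma 2.1, $E_0e^{-Y(m+t)}$ tends to $1$ as $t\to-\infty$ and to $0$ as $t\to+\infty$, uniformly in $n$. These facts give the tightness of $\log Y(m+t)$. Since $1-e^{-Y(m)}\le Z\le Y(m)$, $\log Z$ is tight too.

**Step 3: the gap is exponential.** Assume (5.1). From now on, all estimates are uniform for $h$ in compact subsets of $(0,\infty)$ and for bounded $s-m$. For each of the windows $[0,k)$, $[k,2k)$, $[0,2k)$ and $[2k,4k)$, we have $0\le J\le e^{\rho h}$ and
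$$J\to e^{\rho h}e^{-(\rho+\lambda)h}=e^{-\lambda h}\quad\text{in }L^1 .$$

Let $H+\Delta_k$ be the smallest birth time of an entry that does not descend from $v_k$. The map $\Psi=\Psi_{k,2k}$ leaves $H+\Delta_k$ unchanged, so its image lies in $\{\Delta_k>h\}$. On the other hand, if $\Delta_k>h$, then lengthening the window $[0,k)$ by $h$ does not change the winner. Thus
$$\operatorname{im}\Psi_{k,2k}\subset\{\Delta_k>h\}\subset\operatorname{im}\Psi_{0,k}.$$
By (5.2), both outer events have probability $e^{-\lambda h}+o(1)$. Hence
$$P_0(\Delta_k>h)\to e^{-\lambda h},\qquad P_0\big(\{\Delta_k>h\}\setminus\operatorname{im}\Psi\big)\to0. \tag{5.3}$$
In the same way, $P_0(\Delta_{2k}>h)\to e^{-\lambda h}$.

**Step 4: proof of (1.1).** Let $V$ be an $\mathcal F_k$-measurable set of generation-$k$ vertices. For $r\in\{s,s+h\}$ let
$$F_V(r)=\{v_k\in V,\ H\le r,\ H+\Delta_k>s+h\}.$$
Then
$$P_0(F_V(r)\mid\mathcal F_k)=\sum_{v\in V}p_v(r)\pi_v,\qquad\pi_v=\prod_{w\ne v}(1-p_w(s+h))\ge\Phi(s+h).$$

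The map $\Psi$ preserves $V$, $v_k$ and $H+\Delta_k$, and lowers $H$ by $h$. So it sends $F_V(s+h)\cap\{\Sigma>h\}$ onto $F_V(s)\cap\operatorname{im}\Psi$. Since $F_V(s)\subset\{\Delta_k>h\}$, (5.2) and (5.3) give
$$P_0(F_V(s))=e^{-\lambda h}P_0(F_V(s+h))+o(1),$$
uniformly in $V$. Take $V=\{v:p_v(s)>e^{-\lambda h}p_v(s+h)\}$, and then its complement. We obtain
$$E_0\Big[\Phi(s+h)\sum_{|v|=k}\big|p_v(s)-e^{-\lambda h}p_v(s+h)\big|\Big]\to0 .$$
By Step 2, the sum tends to zero in probability. Comparing $m$ and $m+t$ with a common later time gives
$$\sum_{|v|=k}\big|p_v(m+t)-e^{\lambda t}p_v(m)\big|\to0\quad\text{in probability}. \tag{5.4}$$
As $p_v\le1$ and $t$ is arbitrary, this forces $\max_vp_v(m)\to0$. Hence $Y(m+t)-Ze^{\lambda t}\to0$ in probability for every $t$. Monotonicity in $t$ and the tightness of $\log Z$ give (1.1).

**Step 5: proof of (1.2).** Let $O=\{H+\Delta_{2k}\le s+h<H+\Delta_k\}$. We claim that $P_0(O)\to0$. Since $\Delta_{2k}\le\Delta_k$ and both have the same limit law, their difference tends to zero in probability. On $O\cap\{\Delta_k-\Delta_{2k}\le\varepsilon\}$, some generation-$k$ family first reaches $A$ during $(s+h,s+h+\varepsilon]$. By (5.4), the conditional probability of this is at most $CZ(e^{\lambda\varepsilon}-1)+o(1)$. The claim follows.

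Let $q_v(r)$ be the probability, given $\mathcal F_k$, that $v$ has a descendant in $A$ at time $r$. Put $F'_V(r)=F_V(r)\cap\{\mathcal N_r(A)\ge1\}$, so that $P_0(F'_V(r)\mid\mathcal F_k)=\sum_{v\in V}q_v(r)\pi_v$.

On $F'_V(r)\setminus O$, all particles that reach $A$ by time $s+h$ descend from $v_{2k}$, and $\Psi$ translates that whole family by $-h$ in time. Thus $\Psi$ sends the part of $F'_V(s+h)\setminus O$ in its domain into $F'_V(s)$. Conversely, lengthening the window $[k,2k)$ by $h$ shows that every point of $F'_V(s)\setminus O$ is the image of a point of $F'_V(s+h)$. Therefore
$$P_0(F'_V(s))=e^{-\lambda h}P_0(F'_V(s+h))+o(1).$$
As in Step 4, (5.4) holds with $q_v$ in place of $p_v$. This gives (1.2) with $Z'=\sum_vq_v(m)$. Finally,
$$e^{-\rho}\big(p_v(m)-p_v(m-1)\big)\le q_v(m)\le p_v(m),$$
so $\log Z'$ is tight. ∎

## 6. Proof of Theorem 2

If $\lambda(\cdot)$ is constant, then (4.4) implies (5.1), and Proposition 5.1 applies. It remains to check the three cases.

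In case 1, $\Lambda(\cdot,t)$ is invariant under $O(d)$. In model (L), we may replace $B_x$ by $\{x\}$ in (3.1), because $E_0\mathcal N_{t+1}(\{x\})\ge cE_0\mathcal N_t(B_x)$. The kernel $E_x\mathcal N_t(\{y\})$ is symmetric, so stationarity gives $\Lambda(-x,t)=\Lambda(x,t)$. This settles case 2.

Consider case 3 and fix $|x|=1$. The medium contains arbitrarily large boxes on which $\xi=b$, so $\lambda_0=b$. Hence $\Lambda(x,t)-bt$ is nondecreasing in $t$, with a limit $-\alpha\le0$. By (RW), $\alpha\le C(b,d)$. It suffices to find $t$ with
$$\Lambda(x,t)=bt-\alpha<0, \tag{6.1}$$
because then $\mu(x)>t$ and $\Lambda(x,\cdot)$ has slope $b$ on $[t,\infty)$.

Let $\tau$ be the time at which $\zeta$ hits $y=[nx]$. Let $T_0$ and $T_1$ be the times spent before $\tau$ in $\{\xi=0\}$ and $\{\xi=b\}$, and let $R$ be the number of sites visited before $\tau$. Put $e_n=E_0[e^{-bT_0};\tau<\infty]$, and let $\mathbf Q$ be the law of the walk weighted by $e^{-bT_0}\mathbf 1_{\{\tau<\infty\}}/e_n$. By the Feynman–Kac formula, $e_n\ge e^{-bs}E_0\mathcal N_s(\{y\})$ for every $s$. So $e_n\ge e^{-\alpha n-o(n)}$.

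Fix $\varepsilon<1/2$. There are at most $C^r$ connected sets of size $r$ containing $0$, and each contains more than $\varepsilon r$ catalysts with probability at most $2^rp^{\varepsilon r}$. For small $p$, therefore, a.s. every large such set has a fraction at most $\varepsilon$ of catalysts.

Given the sequence of visited sites, each visit to $\{\xi=0\}$ contributes a factor $1/(1+b)$ to the mean of $e^{-bT_0}$. So for large $n$,
$$\mathbf Q(R\ge r)\le(1+b)^{-r/2}/e_n,\qquad\mathbf Q(T_0\ge r)\le e^{-br}/e_n .$$
Thus there is $K=K(b,d)$ with $E_{\mathbf Q}R\le Kn$ and $\mathbf Q(T_0>Kn)\to0$.

Under $\mathbf Q$, the walk up to time $\tau$ is a Doob transform of a killed simple random walk. A Doob transform preserves the diagonal of the Green function. So the expected time spent at a site, given that it is visited, is at most the free value $g_d$, which is finite for $d\ge3$. Hence $E_{\mathbf Q}T_1\le g_d\varepsilon Kn$.

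Put $\varepsilon'=3g_dK\varepsilon$, which we may assume is at most $1$. For large $n$ we have $\mathbf Q(T_0\le Kn,\ T_1\le\varepsilon'n)\ge1/2$. So for some $t_n\le K+2$,
$$e_n\le Cn\,E_0\big[e^{-bT_0};\ nt_n-1<\tau\le nt_n,\ T_1\le\varepsilon'n\big].$$
The last expectation is bounded by each of
$$Ce^{-bnt_n}E_0\mathcal N_{nt_n}(\{y\})\qquad\text{and}\qquad Ce^{-bn(t_n-\varepsilon')}P_0(\tau\le nt_n).$$
The second bound keeps $t_n$ away from zero. Also $P_0(\tau\le(K+2)n)\le e^{-cn}$ with $c=c(b,d)>0$. For a limit point $t$ of $(t_n)$, the two bounds give
$$-\alpha\le\Lambda(x,t)-bt,\qquad bt-\alpha\le b\varepsilon'-c .$$
Choosing $\varepsilon$ so small that $b\varepsilon'<c$ proves (6.1). ∎

## 7. Proof of Theorem 3

We must show that $a(X_N)$ and $a(X_{\hat\jmath})$ in (4.4) are close to $a(x)$. We average along a line, an idea used for Busemann functions in first passage percolation [DaH].

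First note that a.s.
$$m_{A_n}/n\to\mu(x). \tag{7.1}$$
The upper bound is (3.3) with $y=[nx]$ and $t=0$. The lower bound follows from the first two claims of Lemma 3.3, since $\mu\ge n\mu(x)-O(1)$ on $A_n$. Fix an integer $R>\beta\mu(x)$. By (2.2), the winner for $A_n$ has $N\le Rn$ with probability tending to one.

Given $\varepsilon,K,Q$, call $n$ *good* for $\xi$ if the following holds. For every integer $j\in[K,Rn]$ there are $k\in[j,2j]$ and $z\in\mathbb Z^d$ with $|z+kx|\le2\sqrt d$, such that (3.3) holds at $z$ for the target $A_n$ with constants $\varepsilon,Q$, and
$$m_{A_n}(z)-m_{A_n}(0)\ge(\mu(x)-\varepsilon)k. \tag{7.2}$$

**Lemma 7.1.** *For all $\varepsilon,\eta>0$ there are deterministic $K,Q$ such that*
$$\limsup_{n\to\infty}\frac1n\sum_{i=1}^n\mathbb P(i\text{ is not good})\le8\eta .$$

*Proof.* We fix the target $A$ and move the starting point. Put $y_i=-[ix]$, $f_i=m_A(y_i)$ and $L=(2R+1)n$. Choose $0<\delta\le\varepsilon$ with $\delta\mu(x)(2R+1)\le\varepsilon\eta$.

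Call $l$ *regular* if (3.3) holds at $z=y_l$ for the target $A$ with constants $\delta,Q$. By Lemma 3.2 and stationarity, we can fix $Q$ so that each $l$ is irregular with probability at most $\eta/(2R+1)$. Taking $y=y_i$ and $t=f_i$ in (3.3) gives a constant $Q'$ with
$$f_l-f_i\le(1+\delta)\mu(x)(l-i)+Q'\qquad(i\le l,\ l\text{ regular}). \tag{7.3}$$
Let $K\ge2Q'/\varepsilon$.

Call $i\le n$ *deserted* if, for some $1\le j\le Rn$, the interval $[i+j,i+2j]$ contains no regular point. At least half of $[i,i+2j]$ is then irregular. Choosing such intervals greedily from the left covers the deserted points by disjoint intervals. So the expected number of deserted points is at most $2\eta n$.

Call a regular $i\le n$ *slow* if $f_l-f_i<(\mu(x)-\varepsilon)(l-i)$ for some regular $l\in[i+K,L]$. Choosing greedily from the left, cover the slow points by disjoint intervals $[i,l)$ of this kind. Let $\ell$ be their total length; there are at most $\ell/K$ of them. If $L$ is regular, then every gap they leave in $[0,L]$ has a regular right endpoint. Applying (7.3) to the gaps, and using $f_0=0$, we get
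$$f_L\le(1+\delta)\mu(x)L-\varepsilon\ell+Q'(\ell/K+1).$$
By (7.1) and stationarity, $f_L\ge(1-\delta)\mu(x)L$ with probability tending to one. In that case $\ell\le4\eta n+O(1)$. Since $L$ is irregular with probability at most $\eta$, the expected number of slow points is at most $(5\eta+o(1))n$.

The expected number of irregular $i\le n$ is at most $\eta n$. If $i$ is regular, not deserted and not slow, then $i$ is good for the medium seen from $y_i$, with $z=y_{i+k}-y_i$ for a regular $i+k\in[i+j,i+2j]$. Stationarity completes the proof. ∎

Fix a typical $\xi$ and a large good $n$. Suppose that $H\le m_{A_n}+T$, that $N\le Rn$, and that the event of Proposition 4.2 holds, with $K_0$ large compared with $T$ and the constants of Lemma 7.1.

Let $j\in\{\hat\jmath,N\}$, and take $k,z$ as in (7.2). Apply (3.3) at $z$ with $y=X_j$ and $t=D_j=H-W_j$. Together with (4.5) and (7.2), this gives
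$$\mu(X_j)+k\mu(x)\le\mu(X_j+kx)+C\varepsilon j,$$
where $C$ is deterministic and independent of $\varepsilon$. The pair $(X_j/j,k/j)$ lies in the compact set $\{|y|\le1,\ \mu(y)\ge1/(2\beta)\}\times[1,2]$. By Lemma 3.1(b),(c) and compactness, $|a(X_j)-a(x)|\le\omega(\varepsilon)$, where $\omega$ is deterministic and $\omega(0+)=0$.

Put
$$\chi_n(\xi)=E_0\Big[1\wedge\max_{k_n\le k\le N}|S_k/k-a(x)|\Big].$$
By (4.4), $\chi_n\le\omega(\varepsilon)+C\varepsilon$ for all large good $n$. Lemma 7.1 then gives $n^{-1}\sum_{i\le n}\mathbb E\chi_i\to0$. So $\mathbb E\chi_n\to0$ along a deterministic set of density one.

Every subsequence of this set has a further subsequence along which $\chi_n\to0$ a.s. Along it, Proposition 5.1 gives $\mathcal E(A_n,k_n,\lambda(x))\to0$ a.s. Bounded convergence finishes the proof. The tightness assertion is the first part of Proposition 5.1. ∎

## 8. Proof of Theorem 4

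Theorem 2 identifies the form of any limit, so it remains to prove uniqueness. We use the classical crossing argument, as in [LS92, N]; see [CDa] for the lattice.

Let $\mathcal L$ be the generator of the walk, and consider the equation
$$\partial_tu=\mathcal Lu+\xi u(1-u). \tag{8.1}$$
The function $\tilde u_n(x,t)=P_x(M_t\ge n)$ solves (8.1) everywhere. The function $u_n(x,t)=u_{[n,\infty)}(x,t)$ solves it for $x<n$ and equals $1$ for $x\ge n$. Both start from $\mathbf 1_{\{x\ge n\}}$. By (2.6), $m_n\le\tilde m_n\le m_n+C$.

Time derivatives are bounded, so the sequences $u_n(x,m_n+t)$ and $\tilde u_n(x,\tilde m_n+t)$ are relatively compact for locally uniform convergence. Every limit $w$ solves (8.1) on $\mathbb Z\times\mathbb R$ and has $w(0,0)=1/2$. Let $w,w'$ be two limits, from either sequence. We show that $w=w'$.

If $w$ comes from the first sequence, put $f(x,t)=u_n(x,t)-w'(x,t-m_n)$; otherwise use $\tilde u_n$ and $\tilde m_n$. Where both terms solve (8.1), we have $\partial_tf=\mathcal Lf+cf$ with $|c(x,t)|\le b$. So the positive and negative parts satisfy $\partial_tf^\pm\le(\mathcal L+b)f^\pm$ for a.e. $t$.

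Consider $g(x,y,t)=f^+(x,t)f^-(y,t)$ on $\{x\le y\}$. It vanishes at $t=0$ and on the diagonal. In the case of $u_n$ it also vanishes for $y\ge n$. Elsewhere it satisfies $\partial_tg\le(\mathcal L_x+\mathcal L_y+2b)g$. Gronwall's lemma applied to $\sup_{x\le y}g$ gives $g\equiv0$.

Letting $n\to\infty$, we find that there are no $x<y$ and $t$ with $(w-w')(x,t)>0>(w-w')(y,t)$. The same holds with $w$ and $w'$ exchanged. So $(w-w')(\cdot,t)$ does not change sign, for any $t$. If it were not identically zero at some $t<0$, the Feynman–Kac formula would give $w(0,0)\ne w'(0,0)$. Hence $w=w'$ for $t<0$, and then for all $t$. Both sequences therefore converge to the same $w$.

It follows that
$$\Phi_k(t):=\prod_{|v|=k}\big(1-w(X_v,t-S_v)\big)=\lim_{n\to\infty}P_0(H_n>m_n+t\mid\mathcal F_k)$$
is a bounded martingale with mean $1-w(0,t)$. Call its limit $\Phi_\infty(t)$. If $k_n\to\infty$ slowly enough, then $P_0(H_n>m_n+t\mid\mathcal F_{k_n})\to\Phi_\infty(t)$ in probability for all rational $t$. By Theorem 2, $Z:=-\log\Phi_\infty(0)$ lies in $(0,\infty)$ a.s., and $\Phi_\infty(t)=\exp(-Ze^{\lambda t})$ for these $t$. By continuity,
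$$1-w(0,t)=E_0\exp(-Ze^{\lambda t})\qquad(t\in\mathbb R).$$

This proves the first assertion. It also proves the second in any range $|t-\tilde m_n|\le T$. For large $T$, both terms in the second assertion are close to $1$ when $t-\tilde m_n<-T$, by Lemma 2.1. Both are close to $0$ when $t-\tilde m_n>T$, by (2.6). ∎

## References

[A] E. Aïdékon, Convergence in law of the minimum of a branching random walk, *Ann. Probab.* 41 (2013).

[BH] S. Bocharov, S. C. Harris, Limiting distribution of the rightmost particle in catalytic branching Brownian motion, *Electron. Commun. Probab.* 21 (2016).

[Bu] E. Vl. Bulinskaya, Fluctuations of the propagation front of a catalytic branching walk, *Theory Probab. Appl.* 64 (2020).

[CH] P. Carmona, Y. Hu, The spread of a catalytic branching random walk, *Ann. Inst. H. Poincaré Probab. Statist.* 50 (2014).

[CDa] J. Černý, F. Dalessi, Tightness of the maximum of branching random walk in random environment and zero-crossings of solutions to discrete parabolic differential equations, arXiv:2601.09214.

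[CD] J. Černý, A. Drewitz, Quenched invariance principles for the maximal particle in branching random walk in random environment and the parabolic Anderson model, *Ann. Probab.* 48 (2020).

[CDO] J. Černý, A. Drewitz, P. Oswald, On the tightness of the maximum of branching Brownian motion in random environment, arXiv:2212.12390.

[CP] F. Comets, S. Popov, On multidimensional branching random walks in random environment, *Ann. Probab.* 35 (2007); Shape and local growth for multidimensional branching random walks in random environment, *ALEA* 3 (2007).

[DaH] M. Damron, J. Hanson, Busemann functions and infinite geodesics in two-dimensional first-passage percolation, *Comm. Math. Phys.* 325 (2014).

[DH] F. M. Dekking, B. Host, Limit distributions for minimal displacement of branching random walks, *Probab. Theory Related Fields* 90 (1991).

[KR] S. Karlin, Y. Rinott, Classes of orderings of measures and related correlation inequalities I, *J. Multivariate Anal.* 10 (1980).

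[KLZ] Y. H. Kim, E. Lubetzky, O. Zeitouni, The maximum of branching Brownian motion in $\mathbb R^d$, *Ann. Appl. Probab.* 33 (2023).

[K] X. Kriechbaum, Tightness for branching random walk in a space-inhomogeneous random environment, arXiv:2408.01555.

[LS87] S. Lalley, T. Sellke, A conditional limit theorem for the frontier of a branching Brownian motion, *Ann. Probab.* 15 (1987).

[LS88] S. Lalley, T. Sellke, Traveling waves in inhomogeneous branching Brownian motions I, *Ann. Probab.* 16 (1988).

[LS92] S. Lalley, T. Sellke, Limit theorems for the frontier of a one-dimensional branching diffusion, *Ann. Probab.* 20 (1992).

[LTZ] E. Lubetzky, C. Thornett, O. Zeitouni, Maximum of branching Brownian motion in a periodic environment, *Ann. Inst. H. Poincaré Probab. Statist.* 58 (2022).

[N] G. Nadin, Critical travelling waves for general heterogeneous one-dimensional reaction–diffusion equations, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 32 (2015).

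[NS] Y. Nishimori, Y. Shiozawa, Limiting distributions for the maximal displacement of branching Brownian motions, *J. Math. Soc. Japan* 74 (2022).

[P] C. J. Preston, A generalization of the FKG inequalities, *Comm. Math. Phys.* 36 (1974).
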